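\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\rcal}{{\mathcal R}}
\newcommand{\dcal}{{\mathcal D}}
\newcommand{\lcal}{{\mathcal L}}
\newcommand{\wcal}{{\mathcal W}}
\newcommand{\jcal}{{\mathcal J}}
\newcommand{\tO}{\widetilde\Omega}
\newcommand{\ind}{\operatorname{ind}}
\newtheorem{maintheo}{{\sc Theorem}}
\newtheorem{maincor}{{\sc Corollary}}
\newtheorem{prop}{{\sc Proposition}}[section]
\newtheorem{lem}[prop]{{\sc Lemma}}
\numberwithin{equation}{section}

\title[Smooth convex domains of revolution]{Inverse spectral problem for smooth convex domains of revolution in $\R^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In every dimension $n\ge 3$ we exhibit an open and dense set of smooth strictly convex domains of revolution, each of which is determined by its Dirichlet or Neumann eigenvalues among all smooth strictly convex domains of revolution. We assume neither analyticity, nor a mirror symmetry, nor a simple length spectrum, and no genericity is required of the competing domain. The proof recovers the geodesic flow of the boundary from the singularities that whispering gallery orbits produce in the wave trace.
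\end{abstract}

\section{Introduction and the Statement of results}

This article solves Kac's problem within the class of $C^\infty$ strictly convex solids of revolution, for an open and dense set of profiles (Theorem \ref{MAIN}). Zelditch \cite{Z2} in the plane, and Hezari--Zelditch \cite{HZ1} in $\R^n$, proved uniqueness for real analytic domains with reflection symmetries. Their method finds the Taylor series of the boundary at one bouncing ball orbit, so it cannot determine a boundary that is only smooth. In the smooth category, nearly circular ellipses are spectrally determined \cite{HZ2}, and nearly circular plane domains with an axis of symmetry admit no symmetric isospectral deformations \cite{DKW}. We know of no earlier uniqueness theorem that covers an open set in an infinite dimensional class of smooth Euclidean domains. The counterexamples of \cite{U,GWW} all have corners.

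\subsection{Statement of results}

Fix $n\ge3$ and a boundary condition $B$, either Dirichlet or Neumann. For a bounded domain $\Omega\subset\R^n$, let Spec$_B(\Omega)$ be the sequence of eigenvalues $\lambda_j^2$ of $-\Delta$, repeated according to multiplicity.

Let $\rcal$ be the class of bounded convex domains whose boundary is $C^\infty$, has positive principal curvatures, and is invariant under the group $O(n-1)$ fixing a line. Let $\rcal_{\rm sym}\subset\rcal$ consist of those which are also symmetric in a hyperplane orthogonal to that line. Both classes carry the $C^\infty$ topology. In \S\ref{INV} we define a subclass $\dcal\subset\rcal$ by three explicit conditions.

\begin{maintheo}\label{MAIN}
If $\Omega\in\dcal$, $\tO\in\rcal$ and {\rm Spec}$_B(\Omega)={\rm Spec}_B(\tO)$, then $\Omega$ and $\tO$ are congruent. The class $\dcal$ contains an open dense subset of $\rcal$, and $\dcal\cap\rcal_{\rm sym}$ is open and dense in $\rcal_{\rm sym}$.
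\end{maintheo}

The conditions can be checked on examples. By a spheroid we mean an ellipsoid with $n-1$ equal axes.

\begin{maincor}\label{SPH}
Every spheroid other than a ball, whatever its eccentricity, has a neighborhood in $\rcal_{\rm sym}$ all of whose members are determined in $\rcal$ by {\rm Spec}$_B$.
\end{maincor}

The theorem has two limitations. The competitor must be a strictly convex domain of revolution, and we do not decide what happens on the nowhere dense set $\rcal\setminus\dcal$.

\subsection{\label{INV}Invariants of the boundary geodesic flow}

Write $M=\partial\Omega$ and $x=(x',x_n)$, and take the $x_n$-axis as the axis of revolution. Let $R$ be the maximum of $r=|x'|$ on $M$. On a meridian we use the coordinate $u=\pm\sqrt{R^2-r^2}$, with opposite signs on the two sides of the equator. The {\it profile} $f$ is defined by writing arclength as
$$ds=f(u)\,du/r,\qquad -R\le u\le R.$$

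A unit speed geodesic of $M$ has a Clairaut constant $c\in[0,R]$, the norm of its angular momentum. Along it, $u$ oscillates with a period $T(c)$. Let $\Lambda(c)$ be the time average of $\varkappa^{2/3}$, where $\varkappa$ is the curvature of the geodesic as a curve in $\R^n$. Put
\begin{equation}\label{QDEF}
\tau=\frac1{2\pi}\int_0^cT,\qquad Q=\frac{(2\pi)^2\,T'(c)}{c\,T(c)^3}.
\end{equation}
Both $T$ and $\Lambda$ are smooth functions of $c^2$. We may therefore regard $Q$ and $\Lambda$ as smooth even functions of $\tau\in[-\tau_R,\tau_R]$, where $\tau_R=\tau(R)$. A tilde marks the corresponding objects for $\tO$.

Our basic spectral result holds for all pairs of domains. Let $\wcal(t)=\sum_j\cos t\lambda_j$ be the wave trace.

\begin{maintheo}\label{GERMS}
Let $\Omega,\tO\in\rcal$ have wave traces with the same singular support. Then every open interval in $(-\tau_R,\tau_R)$ on which $Q\Lambda'\neq0$ contains an open subinterval on which
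$$Q(\tau)=\sigma^2\widetilde Q(\sigma\tau+b),\qquad \Lambda(\tau)=\gamma\,\widetilde\Lambda(\sigma\tau+b)$$
for some constants $\sigma,\gamma>0$ and $b\in\R$.
\end{maintheo}

The class $\dcal$ consists of the domains for which these pieces fit together in only one way. Precisely, $\Omega\in\dcal$ if the following hold.
\begin{enumerate}
\item[(i)] For some $k$, the map
$$\jcal(\tau,\sigma)=\big(\sigma^2Q(\tau),\,\sigma^3Q'(\tau),\dots,\sigma^{k+2}Q^{(k)}(\tau)\big)$$
is an injective immersion of $[-\tau_R,\tau_R]\times(0,\infty)$ into $\R^{k+1}$.
\item[(ii)] $\Lambda'$ has no zero of infinite order in $[-\tau_R,\tau_R]$.
\item[(iii)] The odd part of $f$ either vanishes identically or has no zero of infinite order in $[-R,R]$.
\end{enumerate}
Condition (i) says that no piece of $Q$ is a rescaled copy of another piece. It allows $Q$ to change sign.

\subsection{Determining the profile from the invariants}

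A family of closed geodesics on $M$ of length $\ell$ is approximated by billiard orbits with $q$ reflections, whose lengths are
\begin{equation}\label{MMASY}
\ell-\frac{(\ell\Lambda(c))^3}{24\,q^2}+O(q^{-4}).
\end{equation}
The rate of convergence attaches the label $\Lambda(c)$ to the length $\ell$. The families are indexed by points of $\Z^2$, so matching both lengths and labels for two domains produces smooth homogeneous maps that send many lattice points to lattice points. Such maps must be linear, and this gives Theorem \ref{GERMS}. Conditions (i) and (ii) then determine $T$ and $\Lambda$. Finally, $T$ gives the even part of $f$, and $\Lambda$ or the volume gives the odd part.

\subsection{Discussion and Comparison of Methods}

For closed surfaces of revolution, B\'erard \cite{Be} and Gurarie \cite{Gu} used the joint spectrum of the Laplacian and the rotation generator. Zelditch \cite{Z1} used the spectrum alone, for analytic surfaces with simple length spectrum, and asked whether analyticity could be relaxed. Abbondandolo--Mazzucchelli \cite{AbM} describe the spheres of revolution that share a marked length spectrum. In our notation they share the even part of $f$, and the rest is invisible to their lengths. Here the data are unmarked, and the spectrum is that of the solid, whose billiard flow need not be integrable.

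The planar form of \eqref{MMASY} is due to Marvizi--Melrose \cite{MM}. Two devices in \S\ref{CANCEL} appear, for plane domains, in work of Zhou \cite{Zh}: discarding a sparse set of $q$ by Yomdin's theorem, and showing that two matching sequences differ by an integer factor in $q$. Lemma \ref{SOGA} is a one-sided variant, for complex amplitudes, of a theorem of Soga \cite{So} that is also used in \cite{HZ2}.

What is new is the treatment of equal lengths. Simplicity of the length spectrum is not an open condition, and we cannot impose it on $\tO$. We show instead that almost all coincidences of labelled lengths come from linear maps. A Morse index computation then shows that, on a sublattice, the coinciding contributions cannot cancel.

\section{Background}

\subsection{Geodesics on the boundary}

The profile is positive and smooth on $[-R,R]$, with $f(\pm R)=R$ and $(u/f)'>0$. Conversely, every such pair $(R,f)$ defines a domain in $\rcal$ through $dx_n=\sqrt{f^2-u^2}\,du/r$ (compare \cite[Ch.~4]{Bes}). Reflecting the domain replaces $f(u)$ by $f(-u)$. We have
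\begin{equation}\label{VOL}
|M|=|S^{n-2}|\int_{-R}^R r^{n-3}f\,du,\qquad |\Omega|=|B^{n-1}|\int_{-R}^R r^{n-2}\sqrt{f^2-u^2}\,du .
\end{equation}
Both numbers are heat invariants.

The principal curvature along the parallels is
$$\kappa=r^{-1}\sqrt{1-u^2/f^2}=R^{-1}+O(u^2).$$
Along the meridians it is $d(r\kappa)/dr=\kappa+r^2p$, where $p=-\kappa'(u)/u$.

Put $Y=R^2-c^2$. A geodesic with Clairaut constant $c$ satisfies $u=\sqrt Y\cos\phi$ and $dt=f\,d\phi$. By Euler's formula its curvature is $\varkappa=\kappa+(Y-u^2)p$. Hence $\Lambda=K/T$, where
\begin{equation}\label{TK}
T=\int_0^{2\pi}f\,d\phi=2\int_{-\sqrt Y}^{\sqrt Y}\frac{f\,du}{\sqrt{Y-u^2}},\qquad
K=2\int_{-\sqrt Y}^{\sqrt Y}\frac{f\varkappa^{2/3}\,du}{\sqrt{Y-u^2}} .
\end{equation}
These are smooth in $Y\in[0,R^2]$, and $\Lambda=R^{-2/3}$ at $c=R$. By Abel inversion, $T$ determines the even part of $f$.

For $0<c<R$, a geodesic lies in a three dimensional space containing the axis. In one period it turns about the axis through an angle $2\pi\rho(c)$. Let $I(c)$ be the meridional action:
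$$\rho=\frac c{2\pi}\int_0^{2\pi}\frac{f\,d\phi}{r^2},\qquad I=\frac1\pi\int_{-\sqrt Y}^{\sqrt Y}\frac{f\sqrt{Y-u^2}}{r^2}\,du .$$
Since $f\equiv R$ gives $\rho\equiv1$, and $(f-R)/r^2$ is smooth, $\rho$ extends smoothly to $[0,R]$ with $\rho(0)=1$. Directly from the formulae,
\begin{equation}\label{ACT}
I'=-\rho,\qquad I-cI'=T/2\pi,\qquad T'=2\pi c\rho',\qquad I(R)=0 .
\end{equation}
It follows that the plane curve $\Gamma=(c,I(c))$ satisfies
\begin{equation}\label{HILL}
\det(\Gamma,\Gamma_\tau)=-1,\qquad \Gamma_{\tau\tau}=-Q\,\Gamma .
\end{equation}
Thus $Q$ is its centro-affine curvature. The dual curve $v=(\rho,1)/T$ satisfies
\begin{equation}\label{DUAL}
\langle v,\Gamma\rangle=1/2\pi,\qquad \langle v',\Gamma\rangle=0 .
\end{equation}
Where $\rho'\neq0$, these equations determine $\Gamma$ from $v$, and $v$ has non-zero curvature.

The geodesics with constant $c\in(0,R)$ close up at time $\ell$ exactly when $m=\ell v(c)\in\Z^2$. We then call $(m,c)$ a {\it torus of length $\ell$}. It makes $m_1$ turns about the axis and $m_2$ meridional oscillations.

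We call $\ell>0$ {\it regular} if it is not an integer multiple of $2\pi R$, of $T(0)$, or of a critical value of $T$. By \eqref{ACT}, all closed geodesics of a regular length $\ell$ belong to tori with $\rho'(c)\ne0$. By compactness there are finitely many such tori, and no other length of a closed geodesic is close to $\ell$.

\subsection{Billiard map}

The billiard map $\beta$ acts on $B^*M=\{(y,\eta)\in T^*M:|\eta|\le1\}$ and has generating function $d(y,y')=|y-y'|$. Periodic orbits with $q$ reflections are the critical points of
$$\lcal_q=\sum_{i\in\Z/q\Z}d(y_i,y_{i+1})$$
on $M^q$, away from the diagonals $y_i=y_{i+1}$.

We use the interpolating Hamiltonian of Melrose \cite{Me} (see \cite{MM}, and \cite{KP} for general $n$). There is a smooth defining function $\zeta$ of $S^*M$ in $B^*M$ with the following property. Put $h=-\frac23\zeta^{3/2}$ and let $\beta_0$ be the time one map of $h$. Then $\beta$ and $\beta_0$ agree to infinite order at $S^*M$, in coordinates in which $\sqrt\zeta$ is the normal variable.

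The Taylor series of $\zeta$ is unique. So local choices patch together, and by averaging we may take $\zeta$ to be $O(n-1)$-invariant. A short chord has length $\sim2\sqrt{1-|\eta|^2}/\varkappa$, and therefore
\begin{equation}\label{ZETA}
\zeta=\varkappa^{-2/3}(1-|\eta|^2)+O\big((1-|\eta|^2)^2\big).
\end{equation}
The action integral along the flow of $h$ is an invariant generating function $d_0$ for $\beta_0$, and $d-d_0$ vanishes to infinite order on the diagonal. We write $\lcal_q^0$ for the sum formed with $d_0$.

\subsection{Wave trace}

By the Poisson relation \cite{AM,PS}, each positive singularity of $\wcal$ is the length of a periodic billiard orbit or of a closed geodesic of $M$. We also need the standard parametrix at transversally reflected rays.

\begin{prop}\label{BB}
Let $0\le\chi\in C_0^\infty(0,\infty)$. Suppose that no closed geodesic of $M$ has its length in {\rm supp}$\,\chi$, and that all periodic billiard orbits with length in {\rm supp}$\,\chi$ have $q$ reflections. Then, as $\lambda\to+\infty$,
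$$\int e^{i\lambda t}\chi(t)\wcal(t)\,dt=C_q\lambda^{q(n-1)/2}\int_{M^q}e^{i\lambda\lcal_q(y)}a(y,\lambda)\,dy+O(\lambda^{-\infty}).$$
Here $C_q\ne0$ is a constant, and $a$ is a classical symbol of order $0$ supported in any prescribed neighborhood of those orbits. At each of them the principal term of $a$ is a positive multiple of $\chi(\lcal_q)$.
\end{prop}

This is the parametrix of Guillemin--Melrose \cite{GM} in the boundary form of Balian--Bloch; see \cite[\S\S3--6]{HZ1}, and \cite{KKV} for nearly degenerate planar orbits. It is usually stated at a non-degenerate orbit, so we recall why non-degeneracy plays no role.

Place the origin inside $\Omega$, and let $\nu$ be the outer normal. For normalized eigenfunctions $\varphi_j$, Rellich's identity writes $2\lambda_j^2$ as
$$\int_M(x\cdot\nu)|\partial_\nu\varphi_j|^2\qquad\text{or}\qquad\int_M(x\cdot\nu)\big(\lambda_j^2\varphi_j^2-|\nabla_M\varphi_j|^2\big),$$
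according to the boundary condition. So $-\wcal''$ is the trace of the boundary wave kernel against an operator whose symbol is positive inside $B^*M$. By propagation of singularities, only microlocal neighborhoods of the periodic orbits contribute. There the boundary wave kernel at frequency $\lambda$ is the $q$-th power of the one-chord operator, up to a constant and to elliptic factors with positive symbols. The kernel of the one-chord operator is $(\lambda/2\pi i)^{(n-1)/2}e^{i\lambda d(y,y')}$ times a classical symbol with positive principal term.

\subsection{Two counting lemmas}

Call a bounded subset of $\R$ {\it thin} if, for every $\epsilon>0$, it can be covered by $O(\delta^{-\epsilon})$ intervals of length $\delta$ as $\delta\to0$.

\begin{lem}[Yomdin \cite{Y}]\label{YOM}
The critical values that a $C^\infty$ function takes on a compact set form a thin set.
\end{lem}

In particular, the lengths of the periodic orbits with at most $q_0$ reflections form a thin set. Indeed, their chords are bounded below in length. One very short chord would make all of them nearly tangent and short, whereas a closed polygon turns through at least $2\pi$.

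\begin{lem}[cf. Jarn\'ik \cite{J}]\label{JAR}
Let $\varphi\in C^2[a,b]$ with $\varphi''\neq0$ everywhere, and let $C>0$. For $t\geq1$, the number of integers $k\in[ta,tb]$ with ${\rm dist}(t\varphi(k/t),\Z)\le Ct^{-2}$ is $O(t^{2/3})$.
\end{lem}

\begin{proof}
Suppose three such integers lie in an interval of length $\epsilon t^{1/3}$. For small $\epsilon$ and large $t$, the corresponding lattice points span a triangle of area less than $1/2$, so they are collinear. But their second divided difference has size $\asymp t^{-1}$, up to an error $O(t^{-2})$. This is a contradiction.
\end{proof}

\section{Periodic orbits near a torus of closed geodesics}

\begin{prop}\label{TUBE}
Let $(m,c)$ be a torus of length $\ell$ with $\rho'(c)\neq0$. For all large $q$ there is a compact submanifold $N_q\subset M^q$ of dimension $2n-4$, with a tubular neighborhood $U_q$, such that:
\begin{enumerate}
\item[(a)] On each fiber of $U_q\to N_q$, the function $\lcal_q$ has exactly one critical point. It is non-degenerate, of Morse index
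\begin{equation}\label{INDEX}
q+2m_2+(n-3)(2m_1-1)-e,\qquad e\in\{1,2\}.
\end{equation}
\item[(b)] The fiberwise critical value $S_q\in C^\infty(N_q)$ is given, uniformly on $N_q$, by \eqref{MMASY}.
\end{enumerate}
If $\ell$ is regular, there are $\delta>0$ and $q_0$ with the following property. Every periodic orbit with $q\ge q_0$ reflections and length in $(\ell-\delta,\ell+\delta)$ lies in the set $U_q$ of some torus of length $\ell$.
\end{prop}

\begin{proof}
{\it The model.} We first work in a fixed $\R^3$ containing the axis. There $\zeta$ commutes with the angular momentum, so near the torus there are action-angle variables $(\mathbf I,\theta)$ with $\zeta=\zeta(\mathbf I)$. The curve $\{\zeta=0\}$ is $\Gamma$. The map $\beta_0$ is $\theta\mapsto\theta+\nabla h(\mathbf I)$, and its $q$-periodic orbits of class $m$ are given by $q\nabla h=2\pi m$.

Since $\rho'(c)\ne0$, the points where $-\nabla\zeta$ is a positive multiple of $m$ form a smooth curve transverse to $\Gamma$. Parametrize it by $\zeta$ and write $2\pi m=-t(\zeta)\nabla\zeta$. By \eqref{ZETA}, the flow of $-\zeta$ runs along geodesics at speed $2\varkappa^{-2/3}$ when $\zeta=0$. Hence $t(0)=\ell\Lambda(c)/2$.

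The periodicity condition becomes $q\sqrt\zeta=t(\zeta)$. For large $q$ it has a unique small solution, $\zeta=t(0)^2q^{-2}+O(q^{-4})$. Let $N_q$ be the set of the resulting polygons together with their images under $O(n-1)$. It is parametrized by a joint level set of $\zeta$ and the Clairaut constant, so it has dimension $2n-4$.

Along the curve, $d(2\pi m\cdot\mathbf I)=-t\,d\zeta$. So on $N_q$,
$$\lcal_q^0=2\pi m\cdot\mathbf I-qh=\ell-t(0)\zeta+\tfrac23t(0)\zeta+O(\zeta^2),$$
which is \eqref{MMASY}. We also note that
$$D:=q\nabla^2h=-\tfrac q2\zeta^{-1/2}\,\nabla\zeta\otimes\nabla\zeta-q\zeta^{1/2}\,\nabla^2\zeta$$
has a negative eigenvalue of size $\asymp q^2$. Because $I''(c)\ne0$, its other eigenvalue has size $\asymp1$. Thus $e:=\ind D$ is $1$ or $2$.

\smallskip
{\it The normal Hessian.} By symmetry, the Hessian of $\lcal^0_q$ at a polygon in $\R^3$ is the direct sum of its part in $\R^3$ and $n-3$ copies of a scalar form. Each summand is a periodic Jacobi form.

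In $\R^3$ the linearized return map is the shear by $D$. For the scalar form, infinitesimal rotations give the two independent periodic solutions $x_1(y_i)$ and $x_2(y_i)$, so the return map is the identity. The kernel therefore has dimension $2+2(n-3)$, and it equals the tangent space of $N_q$.

The coefficients of the forms, the inverses of their off-diagonal blocks, and the differentials of $\beta_0^i$ for $i\le q$ are all $O(q^C)$. Variation of constants, with the bound on $D^{-1}$, then shows that the non-zero eigenvalues of the Hessian are at least $q^{-C'}$ in absolute value.

\smallskip
{\it The index.} Let $F_i$ be a periodic solution of the Jacobi equation by invertible matrices, tangent to an invariant Lagrangian manifold. The matrices
$$A_i=-F_i^{T}\,\partial_y\partial_{y'}d_0(y_i,y_{i+1})\,F_{i+1}$$
are then symmetric. Summation by parts shows that the Hessian on the variation $(F_i\xi_i)$ equals
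$$\sum_i\big\langle A_i(\xi_{i+1}-\xi_i),\,\xi_{i+1}-\xi_i\big\rangle .$$
This is the form $\bigoplus A_i$ restricted to the increments with sum zero. On the orthogonal complement of that subspace, the form is $\sum A_i^{-1}$.

In $\R^3$, take $F_i=\partial y_i/\partial\theta$ at a polygon with no vertex at a turning point of $u$. For a Jacobi field, the symplectic pairing with $\partial/\partial\theta$ gives $A_i(\xi_{i+1}-\xi_i)=\delta\mathbf I$. Summing over a period, we get $\sum A_i^{-1}=D$. The index of this part is therefore $\sum\ind A_i-e$.

To find $\ind A_i$, change to the frame $(V,W)$, where $V$ is the projected Hamilton field of $-\zeta$ and $W$ is the rotation field. For vectors $X,X'$ we have
$$-\partial_y\partial_{y'}d\,(X,X')=\langle X^\perp,X'^\perp\rangle/d,$$
where $\perp$ denotes the component normal to the chord. The field $V$ is tangent to a curve of non-zero curvature through the vertices. Its normal components at the two ends of a chord are thus nearly opposite, and $A_i(V,V)<0$.

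The chord enters $\Omega$ at $y_i$ and leaves at $y_{i+1}$. Hence $\det A_i$ has the sign of $-\omega_i\omega_{i+1}$, where $\omega_i$ is the oriented area of $(V,W)$ at $y_i$. The flat difference $d-d_0$ affects neither sign. So $\ind A_i=1$, except that $\ind A_i=2$ when $\omega$ changes sign. This happens at the $2m_2$ turning points of $u$. Thus $\sum\ind A_i=q+2m_2$.

For the scalar form take $F_i=x_1(y_i)$, after a rotation that makes all of these non-zero. Then $A_i$ has the sign of $F_iF_{i+1}$, which is negative $2m_1$ times. Since all solutions are periodic, $\sum A_i^{-1}=0$. The constraint therefore lowers the index by one, to $2m_1-1$. Adding the parts gives \eqref{INDEX} for $\lcal_q^0$.

\smallskip
{\it The perturbation.} Near $N_q$, the derivatives of $\lcal^0_q$ of each order are polynomially bounded in $q$, and those of $\lcal_q-\lcal_q^0$ are $O(q^{-\infty})$. The implicit function theorem in a tube of radius $q^{-C''}$ gives (a) and (b).

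Finally, let $\ell$ be regular, and consider periodic orbits with $q\to\infty$ and lengths tending to $\ell$. Some chord has length $O(1/q)$, so $\zeta=O(q^{-2})$ at its endpoint. Over $q$ steps the orbit then follows $\beta_0$ up to $O(q^{-\infty})$. Since it turns through at least $2\pi$, we have $q\sqrt\zeta\asymp1$.

A subsequence therefore converges to a closed geodesic of length $\ell$, which belongs to a torus $(m,c)$. After applying an element of $O(n-1)$, periodicity gives $q\nabla h=2\pi m+O(q^{-\infty})$. So the orbit is within $O(q^{-\infty})$ of $N_q$. This proves the last assertion.
\end{proof}

\section{\label{CANCEL}Non-cancellation in the wave trace}

The critical points of $S_q$ may be arbitrarily degenerate. The next lemma replaces stationary phase.

\begin{lem}\label{SOGA}
Let $N$ be a compact manifold without boundary, of dimension $k\geq1$ and not necessarily connected. Let $S\in C^\infty(N)$ be real, and let $b\sim\sum_{j\ge0} b_j(x)\lambda^{-j}$ be a classical symbol. If $\Re\, b_0>0$ wherever $S$ attains its minimum, then
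$$\mathcal I(\lambda)=\int_Ne^{i\lambda S}b\,dx$$
is not $O(\lambda^{-\infty})$ as $\lambda\to+\infty$.
\end{lem}

\begin{proof}
Assume $\min S=0$, and put $V(\delta)={\rm vol}\{S\le\delta\}$. Then $V(\delta)\gtrsim\delta^{k/2}$, so $V(\delta)\delta^{-k}\to\infty$ as $\delta\to0$. Choosing near maxima of this ratio on intervals $[\delta',\infty)$, we find $\delta_i\to0$ with
$$V(s\delta_i)\le2s^kV(\delta_i)\qquad(s\ge1).$$
Let $\nu_i$ be the push-forward of $b_0\,dx/V(\delta_i)$ under $S/\delta_i$. These measures are uniformly tempered. A subsequence converges to a tempered measure $\nu$ on $[0,\infty)$ with $\Re\,\nu([0,1])>0$.

Suppose that $\mathcal I$ decays rapidly, and let $g\in C_0^\infty(0,\infty)$. Then
$$V(\delta_i)^{-1}\int g(s)\,\mathcal I(s/\delta_i)\,ds\longrightarrow0 .$$
The terms $b_j$ with $1\le j\le k$ contribute $O(\delta_i^j)$ to the left side, and the remainder of the symbol contributes $o(1)$. Hence the Fourier transform $\int e^{ist}d\nu(t)$ vanishes for $s>0$. It is the boundary value of a holomorphic function on the upper half plane, so $\nu=0$. This is a contradiction.
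\end{proof}

\begin{prop}\label{TRANSFER}
Let $\Omega,\tO\in\rcal$ have wave traces with the same singular support. Let $(m,c)$ be a torus of $\Omega$ whose length $\ell$ is regular for both domains. To a torus of either domain with length $\ell$ and label $\Lambda^*$, assign the number
$$\alpha=(\Lambda^*/\Lambda(c))^{3/2}.$$
Suppose that every such torus $(m',c')$ of $\Omega$ with $\alpha\in\N$, including $(m,c)$ itself, has $\alpha=1$ and $m'\in2\Z^2$. Then $\tO$ has a torus of length $\ell$ with $\alpha\in\N$.
\end{prop}

\begin{proof}
Suppose not. Consider the windows
$$J_q=\Big\{t:\ \Big|t-\ell+\frac{(\ell\Lambda(c))^3}{24q^2}\Big|\le q^{-7/2}\Big\}.$$
For large $q$ they contain no length of a closed geodesic of either boundary. Take $q_0$ as in Proposition \ref{TUBE}, for both domains.

For $X\le q\le2X$ the windows are separated by gaps $\gtrsim X^{-3}$. By Lemma \ref{YOM}, only $o(X)$ of them contain the length of an orbit with fewer than $q_0$ reflections.

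Any other orbit with length in $J_q$ belongs to one of the finitely many tori of length $\ell$. By \eqref{MMASY}, its number of reflections is
$$q'=\alpha q+O(q^{-1/2}).$$
If $\alpha$ is irrational, this is possible only for a set of $q$ of density zero, by equidistribution. If $\alpha$ is rational and not an integer, it is impossible for large $q\equiv1$ modulo the denominator of $\alpha$. These finitely many congruences hold on a set of positive density.

We can thus choose a large $q$ with two properties. First, $J_q$ contains no length for $\tO$, so $\widetilde\wcal$ is smooth there. Second, the only orbits of $\Omega$ with length in $J_q$ have $q$ reflections and belong to tori with $\alpha=1$.

Take $\chi\geq0$ supported in $J_q$ and equal to $1$ on its middle half. Apply Proposition \ref{BB}, and then stationary phase in the fibers of the sets $U_q$ of those tori. Up to a constant and a power of $\lambda$, we obtain an integral as in Lemma \ref{SOGA}. Here $N$ is the union of the manifolds $N_q$, which all have the same dimension, and $S=S_q$.

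At a critical point of $S$, the coefficient $b_0$ is a positive number times $(-i)^{\ind}$, where the index is \eqref{INDEX}. Every $m'$ lies in $2\Z^2$, so
$$\ind\equiv q-(n-3)-e\pmod 4,\qquad e\in\{1,2\}.$$
After multiplication by one constant, all these values of $b_0$ have argument $\pm\pi/4$. By Lemma \ref{SOGA}, $\wcal$ is singular in $J_q$. This contradicts the smoothness of $\widetilde\wcal$ there.
\end{proof}

\section{Lattice points and the Proof of Theorem \ref{GERMS}}

In this section we use $c$ as the variable. Call an open interval $J\subset(0,R)$ {\it active} if $\rho'\Lambda'\neq0$ on $J$. By evenness it suffices to prove the theorem for such intervals.

Let $\Omega^*$ be either $\Omega$ or $\tO$. We say that $J$ is {\it linked} to $\Omega^*$, with factor $j\in\N$, if there are a diffeomorphism $\psi$ of $J$ onto an interval in $(0,R^*)$ and a matrix $g\in GL_2(\R)$ such that
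\begin{equation}\label{LINK}
v^*\circ\psi=g\,v,\qquad \Lambda^*\circ\psi=j^{2/3}\Lambda .
\end{equation}
Then $\psi(J)$ is also active. By \eqref{DUAL}, $\Gamma^*\circ\psi=(g^T)^{-1}\Gamma$. By \eqref{HILL}, $\tau^*\circ\psi$ is then an affine function $\sigma\tau+b$, and $Q(\tau)=\sigma^2Q^*(\sigma\tau+b)$. Evenness lets us take $\sigma>0$.

So it is enough to show that every active interval has a subinterval linked to $\tO$. Links can be restricted and composed.

\subsection{Reduction to a maximal interval}

If some subinterval of $J$ is linked to $\Omega$ with a factor $j\ge2$, replace $J$ by the image of that subinterval. This multiplies $\inf_J\Lambda$ by at least $2^{2/3}$, so it can be done only finitely often. We may therefore assume:
\begin{equation}\label{TOP}
\text{no subinterval of $J$ is linked to $\Omega$ with a factor $j\geq2$.}
\end{equation}

\subsection{Sheets}

Only finitely many integers $j\geq 1$ can satisfy $\Lambda^*(c^*)=j^{2/3}\Lambda(c)$, since the labels are bounded above and below by positive constants. The critical values and the endpoint values of $\Lambda^*$ form a compact null set. Shrink $J$ so that its closure lies in an active interval and each $j^{2/3}\Lambda(\overline J)$ avoids these sets.

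The solutions $c^*$ are then given by finitely many diffeomorphisms $c^*=\psi(c)$, which we call {\it sheets}. On the open cone $\mathcal C=\{tv(c):t>0,\ c\in J\}$, each sheet defines a smooth map
$$\Phi_\psi(tv(c))=t\,v^*(\psi(c)),$$
homogeneous of degree one. Its components have the form $m_2\varphi(m_1/m_2)$. Shrinking $J$ again, we may assume that each $\varphi''$ either vanishes identically or vanishes nowhere on the closed interval.

Each $m\in\mathcal C\cap\Z^2$ is a torus of $\Omega$, with a length $\ell(m)\asymp|m|$. The tori of $\Omega^*$ with the same length and with $\alpha\in\N$ correspond exactly to the sheets for which $\Phi_\psi(m)\in\Z^2$.

\begin{lem}\label{MOST}
For all $m\in\mathcal C\cap\Z^2$ outside a set of density zero, the length $\ell(m)$ is regular for both domains, and $\Phi_\psi(m)\in\Z^2$ only if $\Phi_\psi$ is a linear map in $GL_2(\Q)$.
\end{lem}

\begin{proof}
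By Lemma \ref{YOM}, the non-regular lengths up to $L$ are among the first $O(L)$ multiples of the points of a thin set. They are therefore covered by $O(L^{1+\epsilon})$ intervals of length $L^{-3}$.

If $\ell(m)$ lies in such an interval about $t$, then $m$ is within $O(L^{-3})$ of the arc $t\,v(J)$. The arc $v(J)$ has non-zero curvature and is a graph over its second coordinate. By Lemma \ref{JAR} there are $O(L^{2/3})$ such $m$. In total we exclude $O(L^{5/3+\epsilon})=o(L^2)$ points.

If $\Phi_\psi$ is not linear, one of its components has $\varphi''\ne0$. Applying Lemma \ref{JAR} for each $m_2$, we see that this component is an integer at only $O(L^{5/3})$ points with $|m|\le L$.

If $\Phi_\psi$ is linear and singular, then $\rho^*\circ\psi$ is constant. In that case $\Phi_\psi(m)\in\Z^2$ would make $\ell(m)$ non-regular. If $\Phi_\psi$ is linear with an irrational entry, then the lattice points that it maps into $\Z^2$ lie on a line.
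\end{proof}

\subsection{Conclusion of the proof}

Choose an integer $P\geq1$ such that every sheet with $\Phi_\psi\in GL_2(\Q)$ maps $P\Z^2$ into $2\Z^2$. The identity is one of these sheets. The set $\mathcal C\cap P\Z^2$ has positive density, so it contains a point $m$ as in Lemma \ref{MOST}.

Consider a torus of $\Omega$ with length $\ell(m)$ and $\alpha\in\N$. It lies on a sheet with $\Phi_\psi\in GL_2(\Q)$, and this sheet is a link. Hence $\alpha=1$ by \eqref{TOP}, and $m'=\Phi_\psi(m)\in2\Z^2$.

Proposition \ref{TRANSFER} now applies, and gives a torus of $\tO$ with length $\ell(m)$ and $\alpha\in\N$. By Lemma \ref{MOST} its sheet is linear and invertible. So $J$ is linked to $\tO$. This proves Theorem \ref{GERMS}. \qed

\section{Recovering the profile and the Proof of Theorem \ref{MAIN}}

In \S\S\ref{EVEN}--\ref{ODD} we assume that $\Omega\in\dcal$ and $\tO\in\rcal$ are isospectral.

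\subsection{\label{EVEN}The even part}

\begin{prop}\label{SAME}
We have $\widetilde R=R$, $\widetilde T=T$ and $\widetilde K=K$.
\end{prop}

\begin{proof}
Since $\jcal$ is injective, it never vanishes. By its homogeneity in $\sigma$, it is a proper map into $\R^{k+1}\setminus\{0\}$. Its image $\Sigma$ is thus a closed embedded surface with boundary in $\R^{k+1}\setminus\{0\}$.

By (i) and (ii), $Q\Lambda'$ has finitely many zeros. Theorem \ref{GERMS} gives constants $\sigma,\gamma>0$ and $b$, and an interval, on which $\sigma t+b\in[-\tau_R,\tau_R]$ and
\begin{equation}\label{AGREE}
\widetilde Q(t)=\sigma^2Q(\sigma t+b),\qquad\widetilde\Lambda(t)=\gamma\Lambda(\sigma t+b).
\end{equation}
Take the maximal such interval, and suppose it has an endpoint $t_0$ in $(-\widetilde\tau_R,\widetilde\tau_R)$. By \eqref{AGREE}, $\widetilde Q\widetilde\Lambda'$ does not vanish to infinite order at $t_0$. So it has no zeros in a punctured neighborhood of $t_0$.

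Now apply Theorem \ref{GERMS} with the two domains interchanged. On a dense open subset of that neighborhood, \eqref{AGREE} holds locally, with constants that may vary from one interval to another. The $k$-jet of $\widetilde Q$ therefore lies in $\Sigma$ for all $t$ near $t_0$. It equals $\jcal(\tau(t),\sigma(t))$ for smooth functions $\tau(t)$ and $\sigma(t)$. On the dense open set,
$$\sigma'(t)=0,\qquad\tau'(t)=\sigma(t),\qquad\big(\widetilde\Lambda(t)/\Lambda(\tau(t))\big)'=0 .$$
By continuity these equations hold throughout the neighborhood. Then \eqref{AGREE} extends past $t_0$, a contradiction. So \eqref{AGREE} holds on all of $[-\widetilde\tau_R,\widetilde\tau_R]$.

Since $Q$ and $\widetilde Q$ are even, $\jcal(b,\sigma)=\jcal(-b,\sigma)$, and hence $b=0$. If $\sigma\widetilde\tau_R<\tau_R$, apply Theorem \ref{GERMS} to an interval in $(\sigma\widetilde\tau_R,\tau_R)$. Together with \eqref{AGREE}, this shows that $\jcal$ takes the same value at two different values of $\tau$, contrary to (i). Thus $\sigma\widetilde\tau_R=\tau_R$.

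By \eqref{HILL}, $\widetilde\Gamma(t)=g\Gamma(\sigma t)$ for a matrix $g$. Each curve starts on the positive vertical axis and ends on the positive horizontal axis, so $g$ is diagonal with positive entries. Each has initial slope $-1$, so $g$ is a scalar $\mu>0$.

By \eqref{ACT}, the domains $\mu\Omega$ and $\tO$ have the same $R$ and the same $T$. Their profiles therefore have the same even part, and by \eqref{VOL} their boundaries have the same area. The area is a spectral invariant, so $\mu=1$. Finally $\gamma=1$, because both labels equal $R^{-2/3}$ at the equator.
\end{proof}

\subsection{\label{ODD}The odd part}

We now know that $z=\widetilde f-f$ is odd. Write $f_o$ and $\widetilde f_o$ for the odd parts of the profiles.

Suppose first that $f_o\equiv0$. The function $s\mapsto\sqrt{s^2-u^2}$ is strictly concave for $u\ne0$. So \eqref{VOL} gives $|\tO|<|\Omega|$ unless $z\equiv0$. The volume is a spectral invariant, and hence $\widetilde f=f$.

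Suppose from now on that $f_o$ has no zero of infinite order. Let $k$ be the smaller of the orders of vanishing of $f_o$ and $\widetilde f_o$ at $0$. After reflecting $\tO$ if necessary, $f_o+\widetilde f_o$ has order exactly $k$ at $0$. We show that $z\equiv0$.

\smallskip
{\it A Volterra inequality.} The variation of $\kappa$ with respect to $f$ is $\delta\kappa=u^2E\,\delta f$, where $E=(f^3r^2\kappa)^{-1}>0$. Put $G=\frac23f\varkappa^{-1/3}$. We vary $K$ in \eqref{TK} and integrate the term containing $\delta\kappa'$ by parts. This gives
\begin{equation}\label{VAR}
\delta K=2\int_{-\sqrt Y}^{\sqrt Y}\frac{w\,\delta f\,du}{\sqrt{Y-u^2}},\qquad w=\varkappa^{2/3}+(Y-u^2)E\,(u\,\partial_uG-G).
\end{equation}
We can write $w=\kappa^{2/3}+(Y-u^2)Z$, where $Z$ is a smooth function of $(u^2,Y,f,uf',u^2f'')$. It depends on $f''$ only through a term with a further factor $Y-u^2$.

When the first two arguments vanish, $E=1/(Rf^3)$ and
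\begin{equation}\label{PZERO}
p=R^{-1}\big(f^{-2}-R^{-2}-uf'f^{-3}\big).
\end{equation}
Therefore
\begin{equation}\label{ZZERO}
Z(0,0,\cdot)=\tfrac23R^{1/3}\big(p+E(uf'-f)\big)=-\tfrac23R^{-8/3},
\end{equation}
independently of the last three arguments.

Let $\overline w(u,Y)$ be the average of $w$ over the profiles $f+sz$, $0\le s\le1$. Put
$$H(u,Y)=\overline w(u,Y)-\overline w(-u,Y).$$
This is defined as long as $\varkappa>0$ for those profiles on $|u|\le\sqrt Y$, which will hold in both cases below. Since $\widetilde K=K$ and $z$ is odd,
$$\int_0^{\sqrt Y}\frac{H(u,Y)\,z(u)\,du}{\sqrt{Y-u^2}}=0 .$$
Multiply by $(U^2-Y)^{-1/2}$, integrate over $0<Y<U^2$, and differentiate with respect to $U^2$. The result is
\begin{equation}\label{VOLT}
|H(U,U^2)|\,|z(U)|\le2U\int_0^U\sup_{u^2\le Y\le U^2}|\partial_YH(u,Y)|\;|z(u)|\,du .
\end{equation}

\smallskip
{\it At the equator.} For small $Y$, all the profiles have $\varkappa=R^{-1}+O(Y)$. On the diagonal $Y=u^2$ we have $w=\kappa^{2/3}$, and $\partial\kappa/\partial f=u^2E$. Hence
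$$H(U,U^2)=c_0U^2(f_o+\widetilde f_o)(U)+o(U^{k+2})$$
with $c_0>0$, so that $|H(U,U^2)|\gtrsim U^{k+2}$.

For each of the profiles, the values of $(f,uf',u^2f'')$ at $u$ and at $-u$ differ by $O(u^k)$. By \eqref{ZZERO}, the odd part of $Z$ is $O(Yu^k)$, and the odd part of $\partial_YZ$ is $O(u^k)$. Thus $\partial_YH=O(U^{k+2})$ in \eqref{VOLT}. We get $|z(U)|\le C\int_0^U|z|$, and so $z=0$ near $0$.

\smallskip
{\it Away from the equator.} Suppose that $z=0$ on $[0,u_0]$, with $0<u_0<R$. Then $z$ is flat at $u_0$. For $U$ slightly larger than $u_0$, all the profiles $f+sz$ are $C^2$-close to $f$ on $[-U,U]$.

Let $l\ge0$ be the order of vanishing of $f_o$ at $u_0$. Since $\partial\kappa/\partial f>0$, we have $|H(U,U^2)|\gtrsim(U-u_0)^l$. By the way $Z$ depends on $f''$, we have $\partial_YH=O((U-u_0)^{l-1})$ for $u_0\le u\le\sqrt Y\le U$. So $F(U)=\int_{u_0}^U|z|$ satisfies
$$F'(U)\le\frac{C}{U-u_0}\,F(U).$$
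The function $(U-u_0)^{-C}F(U)$ is therefore non-increasing. It tends to $0$ at $u_0$, because $z$ is flat there. Hence $z$ vanishes beyond $u_0$.

It follows that $z\equiv0$. This proves the first assertion of Theorem \ref{MAIN}.

\subsection{The class $\dcal$ is open and dense}

Condition (i) says that the $k$-jet of $Q$ never vanishes, and that it defines an embedding of $[-\tau_R,\tau_R]$ into the quotient of $\R^{k+1}\setminus\{0\}$ by the weighted dilations. This is an open condition. Having no zero of infinite order on a compact interval is also open. Thus $\dcal\cap\rcal_{\rm sym}$ is open in $\rcal_{\rm sym}$, and $\dcal\setminus\rcal_{\rm sym}$ is open in $\rcal$. For density we use the following criterion.

\begin{lem}\label{ANALYTIC}
Let $f$ be real analytic on $[-R,R]$ with $f(0)\ne R$. Then $\Omega\in\dcal$, unless $Q$ extends to an analytic function on $\R$ with a period in $(0,2\tau_R]$.
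\end{lem}

\begin{proof}
Condition (iii) is clear. For (ii), put $p_0=p(0)$, which is non-zero by \eqref{PZERO}. Then
$$\varkappa=R^{-1}+p_0\big(Y-\tfrac32u^2\big)+o(Y).$$
The time average of $u^2$ is $Y/2+o(Y)$, so $\partial_Y\Lambda\ne0$ at $Y=0$. Since $\Lambda$ is analytic, (ii) holds.

For (i), assume that $Q$ has no such periodic extension. In particular it is not constant. By compactness, it suffices to show that the full Taylor series of $\sigma^2Q(\tau+\sigma t)$ at $t=0$ depends injectively and immersively on $(\tau,\sigma)$.

If immersivity fails, then $Q$ solves $(a+a'\tau)Q'+2a'Q=0$ with $(a,a')\neq0$. So $Q$ is constant or a multiple of $(\tau-\tau_*)^{-2}$. Neither is possible, since $Q$ is even, analytic and non-constant.

If injectivity fails, there is an affine map $A(\tau)=\sigma\tau+b$, different from the identity, with $\sigma>0$, such that $Q=\sigma^2Q\circ A$ near a point $\tau_1$. Both $\tau_1$ and $A\tau_1$ lie in $[-\tau_R,\tau_R]$. There are three cases.
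\begin{itemize}
\item If $\sigma=1$, the relation extends $Q$ periodically, with period $|b|\le2\tau_R$.
\item If $\sigma\neq1$ and the fixed point $\tau_*$ of $A$ lies in $[-\tau_R,\tau_R]$, the Taylor series of $Q$ at $\tau_*$ vanishes. Then $Q\equiv0$.
\item If $\sigma\ne1$ and, say, $\tau_*>\tau_R$, the relation extends $Q$ analytically to $(-\infty,\tau_*)$, and the extension is unbounded near $\tau_*$. But the extension is even on $(-\tau_*,\tau_*)$ and analytic at $-\tau_*$.
\end{itemize}
Each case is a contradiction.
\end{proof}

Now let $f$ be a polynomial profile with $f(0)\ne R$. Its even part is not constant, since it equals $R$ at $u=R$. So $T$ is a non-constant polynomial in $c$.

Continue \eqref{QDEF} along the positive $c$-axis. If $T$ reaches a zero, then $Q$ is unbounded on a finite $\tau$-interval. Otherwise $\tau\to\infty$ and $Q\to0$. In neither case is $Q$ periodic, so $\Omega\in\dcal$ by Lemma \ref{ANALYTIC}.

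Such polynomials are dense among all profiles, even if we require a non-zero odd part. The even ones are dense among even profiles. This completes the proof of Theorem \ref{MAIN}. \qed

\subsection{Proof of Corollary \ref{SPH}}

After scaling, the spheroid has semi-axes $(1,\dots,1,a)$ with $a\ne1$. Its profile is
$$f=\sqrt{a^2+(1-a^2)u^2},$$
so $f(0)\neq R$. By \eqref{TK}, $T$ is concave in $Y$ and $T_Y\neq0$. Since $Q=(2\pi)^2\partial_Y(T^{-2})$, we get
$$\partial_YQ=(2\pi)^2\big(6T_Y^2\,T^{-4}-2T_{YY}\,T^{-3}\big)>0 .$$
Thus $Q'(\tau)\ne0$ on $(0,\tau_R]$. An even periodic function has a critical point at half its period, so $Q$ has no period in $(0,2\tau_R]$. By Lemma \ref{ANALYTIC} the spheroid lies in $\dcal\cap\rcal_{\rm sym}$, which is open in $\rcal_{\rm sym}$. \qed

\end{document}
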